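\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ansatz}[thm]{Ansatz}
\newtheorem{rem}[thm]{Remark}
\newcommand\R{\mathbb R}
\newcommand\e{\varepsilon}
\newcommand\G{\Gamma}
\newcommand\NN{\mathcal N}
\newcommand\OO{\mathcal O}
\newcommand\PP{\mathcal P}
\newcommand\LL{\mathcal L}
\newcommand\RS{\mathcal S}
\newcommand\DD{\mathcal D}
\newcommand\mb{\bar m}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Sharp interface limit for the Landau--Lifshitz--Gilbert equation]
{The motion of curved domain walls: a Hilbert expansion for the sharp interface limit of the Landau--Lifshitz--Gilbert equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

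\begin{abstract}
We consider the Landau--Lifshitz--Gilbert equation with easy-axis anisotropy and an applied field in $\R^d$, $d\ge2$. The damping may be zero. We derive the motion of a curved domain wall as its width $\e$ tends to zero. The limit is not motion by mean curvature. The magnetization angle along the wall is of order $1/\e$, and the graph of the rescaled angle over the wall is a submanifold of codimension two in $\R^{d+1}$. It moves by a combination of the mean curvature flow and the skew mean curvature flow. For $d=2$, without damping or field, this is the binormal flow of a space curve. The result holds for prepared initial data, as long as the limit is smooth and the wall is embedded, with errors of arbitrary order in $\e$. We construct approximate solutions by a Hilbert expansion. We compare them with true solutions by showing that the linearized operator is complex linear up to a bounded term.
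\end{abstract}
\maketitle
\noindent\textbf{Keywords:} {\small Landau--Lifshitz--Gilbert equation, domain wall, sharp interface limit, Hilbert expansion, skew mean curvature flow.}

\section{Introduction}
This paper determines how a thin curved domain wall moves in a uniaxial ferromagnet. We use the Hilbert expansion method, devised for the Cahn--Hilliard equation by Carlen, Carvalho and Orlandi \cite{CCO} and extended to forced equations by Antonopoulou, Karali and Orlandi \cite{AKO}. In that method a single ansatz, built on the interface, is improved order by order, and the motion is read off from compatibility conditions. A spectral estimate then relates the approximation to a true solution, as in \cite{ABC}. Those works treat a scalar dissipative equation. Here the unknown takes values in the sphere and the dynamics may be Hamiltonian. We first describe the model and what is known about it.

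\subsection{The Landau--Lifshitz--Gilbert equation}
The magnetization is a map $m:\R^d\to\mathbb S^2$ with energy
\[
\frac12\int\big(|\nabla m|^2+1-m_3^2\big)\,dx .
\]
The pure phases are $\pm e_3$, where $e_3=(0,0,1)$. For $F=f+i\varphi\in\mathbb C$ set
\begin{equation}\label{prof}
\mb(F)=(\sech f\cos\varphi,\ \sech f\sin\varphi,\ -\tanh f).
\end{equation}
For each constant $\varphi$, the map $\mb(x_d+i\varphi)$ is a flat wall joining the two phases. Thus a wall has an angle as well as a position. Under the Landau--Lifshitz--Gilbert dynamics a force on the wall makes the angle precess, and a torque on the angle displaces the wall.

The classical description of this coupling is due to Slonczewski \cite{Sl,MS}. It is obtained formally, by substituting the profile into the equations. Podio-Guidugli and Tomassetti \cite{PT} derived equations for curved walls in hard ferromagnets by formal matched expansions. Both theories include magnetostatic effects. The rigorous results known to us concern flat walls or symmetric solitons. They include the stability of static walls \cite{Ca}, the stability of precessing walls in a wire \cite{CI}, one-dimensional wall motion in films \cite{CMO}, and the stability of equivariant localized solutions in the plane \cite{GS}.

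If the precession term is deleted and $\varphi$ is constant, the equation reduces to an Allen--Cahn equation, whose interfaces move by mean curvature \cite{dMS}. With precession this reduction fails and there is no comparison principle. As far as we know, no law of motion has been proved for a wall of general shape, with or without damping. We prove one for the local uniaxial model.

\subsection{The $\e$-dependent equation and its limit}
Let $\e$ be the ratio of the width of the wall to its size. In the slow variable $\xi=\e x$, and on the diffusive time scale, the equation is
\begin{equation}\label{LLG}
\alpha\,\partial_tm+m\times\partial_tm=\tau_\e(m):=P_m\Big(\Delta m+\Big(\frac{m_3}{\e^2}+\frac G\e\Big)e_3\Big).
\end{equation}
Here $P_m$ is the projection onto $T_m\mathbb S^2$ and $\alpha\ge0$ is the Gilbert damping. The applied field $G(\xi,t)$ is real, smooth, and bounded with all its derivatives. For $\alpha=0$ and $G=0$, \eqref{LLG} is the Hamiltonian Landau--Lifshitz equation. The energy density is
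\[
e_\e(m)=\frac\e2|\nabla m|^2+\frac1{2\e}(1-m_3^2).
\]

Curvature makes the angle precess at a rate of order $1/\e$. Since the curvature varies along the wall, the angle soon varies on the scale of the width. We therefore write it as $\psi/\e$.

Let $\G_t=\partial\Omega_t$ be the wall, with $m\approx e_3$ in the bounded set $\Omega_t$. Let $\nu$ be the outer normal, $K=\nabla_\G\nu$ the shape operator, $\kappa=\operatorname{tr}K$, and $V$ the normal velocity. A dot denotes the time derivative along normal trajectories. Put
\[
g=\sqrt{1+|\nabla_\G\psi|^2},\qquad \eta=\frac{\nabla_\G\psi}{g}.
\]
We prove that the limit of \eqref{LLG} is the system
\begin{equation}\label{flow}
\alpha V+\frac{\dot\psi}g=-\kappa+K(\eta,\eta)+\frac Gg,\qquad
V-\alpha\frac{\dot\psi}g=-\dv_\G\eta\qquad\text{on }\G_t .
\end{equation}
For a nearly flat wall $\xi_d=y(\xi_1,\dots,\xi_{d-1},t)$ and small $\nabla\psi$, it linearizes to
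\[
\alpha y_t+\psi_t=\Delta y+G,\qquad y_t-\alpha\psi_t=-\Delta\psi .
\]
These are Slonczewski's equations without the magnetostatic torque.

The system \eqref{flow} has a geometric meaning. Let
\[
\Sigma_t=\{(\xi,\psi(\xi,t)):\xi\in\G_t\}\subset\R^{d+1}.
\]
Its normal plane is spanned by $\nu_1=(\nu,0)$ and $\nu_2=(-\nabla_\G\psi,1)/g$. Let $J$ be the rotation of this plane with $J\nu_1=\nu_2$. The normal velocity of $\Sigma_t$ is $\mathbf V=V\nu_1+g^{-1}\dot\psi\,\nu_2$. Its inverse metric is $I-\eta\otimes\eta$, so its mean curvature vector is
\[
\mathbf H=\big(-\kappa+K(\eta,\eta)\big)\nu_1+(\dv_\G\eta)\,\nu_2 .
\]
Hence \eqref{flow} is equivalent to
\begin{equation}\label{geo}
(\alpha-J)\mathbf V=\mathbf H+g^{-1}G\,\nu_1 .
\end{equation}
For $\alpha=0$ and $G=0$ this is the skew mean curvature flow $\mathbf V=J\mathbf H$. If also $d=2$, it is the binormal flow. A translating circle then corresponds to the precessing droplet of \cite{KIK}.

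When $G=0$, every smooth pair $(\G_0,\psi_0)$ generates a smooth solution of \eqref{flow} for a short time. For $\alpha>0$, \eqref{geo} is parabolic after a change of coordinates \cite{SS}. For $\alpha=0$ see \cite{So} if $d\ge3$; the case $d=2$ is classical, see \cite{JS}. Being a graph over an embedded hypersurface is an open condition, so it persists. For general $G$ we assume that a smooth solution is given.

The idea that the angle of a wall is an extra coordinate appears formally for relativistic sigma models in \cite{GPTT}. The skew mean curvature flow is known as the expected law for vortices of the Gross--Pitaevskii equation \cite{Je}. Del Pino, Juneman, Musso and Wei \cite{dPJMW} recently constructed solutions of that equation which follow a given binormal flow. There the vorticity itself concentrates in codimension two. Here the energy concentrates on a hypersurface, and the additional dimension is internal.

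\section{Notations and main results}
\subsection{Local coordinates and the ansatz}
Throughout, $(\G_t,\psi)$, $t\in[0,T]$, is a smooth solution of \eqref{flow}. The hypersurfaces $\G_t$ are closed and embedded, and need not be connected. We parametrize them over $\G=\G_0$ by normal trajectories. We set $\lambda=\alpha+i$. The dot product of complex vectors is bilinear, and repeated indices are summed.

Near $\G_t$ let $r$ be the signed distance, negative in $\Omega_t$, and let $s\in\G$ label the nearest point. Functions of $(s,t)$ are extended to be independent of $r$. At $r=0$ we have
\begin{equation}\label{coord}
\partial_tr=-V,\qquad\partial_ts=0,\qquad\Delta=\partial_r^2+\kappa\partial_r+\Delta_\G .
\end{equation}
Near $r=0$,
\begin{equation}\label{metric}
\nabla u\cdot\nabla u'=\partial_ru\,\partial_ru'+\nabla_\G u\cdot\big(I-2rK+O(r^2)\big)\nabla_\G u' .
\end{equation}
Define
\begin{equation}\label{Phi0}
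\Phi_0=i\psi+gr+\tfrac12\zeta r^2,\qquad\zeta=-gK(\eta,\eta)-i\,\eta\cdot\nabla_\G g,\qquad\rho=\re\Phi_0 .
\end{equation}
Fix $\delta>0$ so small that $(r,s)$ are smooth coordinates and $\partial_r\rho\ge\frac12$ for $|r|\le2\delta$. Then $(\rho,s)$ are coordinates on
\[
\NN_t=\{|r|\le2\delta,\ |\rho|\le\delta\}.
\]
The stretched variable is $z=\rho/\e$. Let $\PP$ be the space of smooth complex functions of $(z,s,t)\in\R\times\G\times[0,T]$ each of whose derivatives grows at most polynomially in $z$.

For a complex function $w(s,t)$ we define the extension
\begin{equation}\label{hat}
\begin{gathered}
\hat w=w+rw'+\tfrac12r^2w'',\qquad w'=-i\,\eta\cdot\nabla_\G w,\\
w''=-\frac\zeta g\,w'-\nabla_\G\log g\cdot\nabla_\G w-i\,\eta\cdot\nabla_\G w'+2iK(\eta,\nabla_\G w).
\end{gathered}
\end{equation}
Let $\chi$ be a smooth cut-off with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Put $L=|\log\e|^2$.

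\begin{ansatz}\label{ans}
Given smooth $w_j(s,t)$ and $W_j\in\PP$, with $w_1=0$, set
\[
\Phi^{(N)}=\Phi_0+\sum_{j=1}^N\big(\e^j\hat w_j+\e^{j+2}W_j(z,s,t)\big)\qquad\text{in }\NN_t .
\]
For $|z|\le L$ let $m^{(N)}=\mb(\Phi^{(N)}/\e)$. For $L\le|z|\le2L$, the first two components of $m^{(N)}$ are those of $\chi(z/L)\,\mb(\Phi^{(N)}/\e)$, and the third is fixed by $|m^{(N)}|=1$ and $z\,m_3^{(N)}<0$. Elsewhere $m^{(N)}=e_3$ in $\Omega_t$ and $m^{(N)}=-e_3$ outside $\Omega_t$.
\end{ansatz}

The real and imaginary parts of $w_j$ correct the position and the angle of the wall. In \cite{CCO,AKO} it is the velocity field that is corrected. We expand the position and the angle instead, so that every correction solves a linear equation.

\subsection{Main results}
Constants $C$ are independent of $\e$, but may depend on $N$, $\alpha$, $G$ and the solution of \eqref{flow}. We write $\partial^\beta$ for derivatives in $(\xi,t)$.

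\begin{thm}\label{T1}
For every $N\ge1$ there are $w_j,W_j$ as in Ansatz \ref{ans} such that, for small $\e$, the map $m^{(N)}$ is smooth and
\[
\alpha\,\partial_tm^{(N)}+m^{(N)}\times\partial_tm^{(N)}=\tau_\e(m^{(N)})+R^{(N)} .
\]
The remainder is supported in $\NN_t$, and for every $\beta$
\begin{equation}\label{bounds}
|\partial^\beta m^{(N)}|\le C_\beta\,\e^{-|\beta|},\qquad|\partial^\beta R^{(N)}|\le C_\beta\,\e^{N-|\beta|}.
\end{equation}
Moreover, in $\NN_t$,
\begin{equation}\label{close}
|\Phi^{(N)}-\Phi_0|+|\nabla(\Phi^{(N)}-\Phi_0)|+|\nabla\Phi^{(N)}\cdot\nabla\Phi^{(N)}-1|\le C\e^2(1+|z|)^C .
\end{equation}
\end{thm}

The construction occupies Sections 3--5. The next theorem, proved in the Appendix, shows that true solutions follow these approximations. In particular they remain regular on all of $[0,T]$.

\begin{thm}\label{T2}
Let $d\ge2$, $\alpha\ge0$, and let $k>d+2$ be even. There is $M_*=M_*(d,k)\ge3$ with the following property. Let $N\ge2M_*$, let $\e$ be small enough, and let $m_0^\e:\R^d\to\mathbb S^2$ satisfy
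\[
\|m_0^\e-m^{(N)}(\cdot,0)\|_{H^k}\le\e^N .
\]
Then \eqref{LLG} has a unique solution with datum $m_0^\e$ such that $m^\e+e_3\in L^\infty(0,T;H^k)$ and $\partial_tm^\e\in L^\infty(0,T;H^{k-2})$. It satisfies
\begin{equation}\label{err}
\sup_{t\in[0,T]}\|m^\e-m^{(N)}\|_{H^k}\le C\e^{N-M_*}.
\end{equation}
The following hold uniformly for $t\in[0,T]$.
\begin{enumerate}
\item[(i)] In $\NN_t$ we have $\big|m^\e-\mb\big((gr+i\psi)/\e\big)\big|\le C\e$. Outside $\NN_t$, $m^\e$ is within $C\e$ of $e_3$ in $\Omega_t$, and of $-e_3$ in the complement of $\Omega_t$.
\item[(ii)] The set $\{m_3^\e(\cdot,t)=0\}$ is a normal graph over $\G_t$ of height at most $C\e^2$.
\item[(iii)] As $\e\to0$, $e_\e(m^\e)\,d\xi$ converges weakly to $2g\,dS$ on $\G_t$. In particular the energy tends to twice the area of $\Sigma_t$.
\end{enumerate}
\end{thm}

Even a wall whose angle is initially constant does not move by mean curvature.

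\begin{cor}\label{C1}
Let $G=0$ and $\psi(\cdot,0)=0$, and let $\kappa_0$ be the mean curvature of $\G_0$. The limiting wall in Theorem \ref{T2} satisfies
\[
V=-\frac{\alpha}{1+\alpha^2}\,\kappa+\frac t{(1+\alpha^2)^2}\,\Delta_\G\kappa_0+O(t^2).
\]
Unless every component of $\G_0$ is a round sphere, there is no constant $c$ such that $V=-c\kappa$ on an interval $[0,t_0]$, $t_0>0$.
\end{cor}
\begin{proof}
By \eqref{flow},
\[
(1+\alpha^2)V=-\alpha\big(\kappa-K(\eta,\eta)\big)-\dv_\G\eta,\qquad\dot\psi|_{t=0}=-\frac{\kappa_0}{1+\alpha^2}.
\]
This gives the expansion. If $V=-c\kappa$, then $c=\alpha/(1+\alpha^2)$ and $\Delta_\G\kappa_0=0$. So $\kappa_0$ is constant on each component, and Alexandrov's theorem applies.
\end{proof}

\begin{rem}
The proofs use $\psi$ only through its derivatives and through $e^{i\psi/\e}$. They therefore apply when $\psi$ is defined modulo a period $P$, for those $\e$ with $P/(2\pi\e)\in\mathbb Z$. For $d=2$ this covers closed walls whose angle winds a number of times of order $1/\e$. The curve $\Sigma_t$ may then be a helix.
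\end{rem}

\begin{rem}
As in \cite{ABC,AKO}, the data must be close to the approximate solution to a high order. We do not treat data that are merely close in energy, or times after the wall touches itself or the limit becomes singular. The nonlocal magnetostatic energy is not part of \eqref{LLG}.
\end{rem}

\section{The construction of the complex phase}
We first rewrite \eqref{LLG} as a scalar equation. The substitution is a complex version of the familiar one that writes an Allen--Cahn solution as the profile of an unknown distance function \cite{ESS}. For complex $\Phi$ put
\begin{equation}\label{S}
\begin{split}
\Theta(\Phi)&=\nabla\Phi\cdot\nabla\Phi-1,\\
\RS(\Phi)&=\lambda\partial_t\Phi-\Delta\Phi+G+\frac1\e\tanh\Big(\frac{\re\Phi}\e\Big)\Theta(\Phi).
\end{split}
\end{equation}

Let $(E_1,E_2)$ be an orthonormal tangent frame along a map $m$, with $m\times E_1=E_2$. We identify a tangent vector $X$ with $X\cdot E_1+iX\cdot E_2$. Then $m\times$ becomes multiplication by $i$. For $j\in\{t,1,\dots,d\}$, the operator $P_m\partial_j$ becomes
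\[
D_j=\partial_j+iA_j,\qquad A_j=\partial_jE_1\cdot E_2 .
\]

\begin{lem}\label{L1}
Let $m=\mb(F)$ with $F=f+i\varphi=\Phi/\e$. In the frame $E_1=\cosh f\,\partial_f\mb$, $E_2=\cosh f\,\partial_\varphi\mb$,
\begin{equation}\label{polar}
\partial_jm=\sech f\,\partial_jF,\qquad P_me_3=-\sech f,\qquad A_j=-\tanh f\,\partial_j\varphi ,
\end{equation}
and
\[
\alpha\,\partial_tm+m\times\partial_tm-\tau_\e(m)=\e^{-1}\sech f\ \RS(\Phi).
\]
\end{lem}
\begin{proof}
The formulas \eqref{polar} follow by differentiating \eqref{prof}. They give
\[
P_m\Delta m=D_j(\sech f\,\partial_jF)=\sech f\,\big(\Delta F-\tanh f\,\nabla F\cdot\nabla F\big).
\]
Now add the other terms of \eqref{LLG}, using $m_3=-\tanh f$.
\end{proof}

The singular term in \eqref{S} suggests the complex eikonal equation $\Theta(\Phi)=0$. We need it, and its linearization, only up to errors of order $r^2$.

\begin{lem}\label{L2}
We have $\Theta(\Phi_0)=O(r^2)$, and $\nabla\Phi_0\cdot\nabla\hat w=O(r^2)$ for every smooth $w$. The system \eqref{flow} is equivalent to
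\begin{equation}\label{flowc}
\lambda\partial_t\Phi_0-\Delta\Phi_0+G=0\qquad\text{on }\G_t .
\end{equation}
\end{lem}
\begin{proof}
By \eqref{metric}, up to $O(r^2)$,
\begin{align*}
\Theta(\Phi_0)&=g^2-|\nabla_\G\psi|^2-1+2r\big(g\zeta+K(\nabla_\G\psi,\nabla_\G\psi)+i\nabla_\G\psi\cdot\nabla_\G g\big),\\
\nabla\Phi_0\cdot\nabla\hat w&=gw'+i\nabla_\G\psi\cdot\nabla_\G w\\
&\quad+r\big(gw''+\zeta w'+\nabla_\G g\cdot\nabla_\G w+i\nabla_\G\psi\cdot\nabla_\G w'-2iK(\nabla_\G\psi,\nabla_\G w)\big).
\end{align*}
Both expressions vanish by \eqref{Phi0} and \eqref{hat}. By \eqref{coord}, on $\G_t$,
\[
\partial_t\Phi_0=-gV+i\dot\psi,\qquad\Delta\Phi_0=\zeta+\kappa g+i\Delta_\G\psi=g\big(\kappa-K(\eta,\eta)+i\dv_\G\eta\big).
\]
The real and imaginary parts of \eqref{flowc} are therefore the two equations \eqref{flow}.
\end{proof}

The corrections $w_j$ will be governed by the operator
\[
\Lambda w=(\lambda\partial_t\hat w-\Delta\hat w)|_{\G_t}.
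\]
For $\alpha=0$ it is of Schr\"odinger type, so the form of its first order terms matters.

\begin{lem}\label{L3}
For smooth complex functions $c$ and $R$ on $\G\times[0,T]$, the problem
\[
\Lambda w+c\re w=R,\qquad w(\cdot,0)=0,
\]
has a smooth solution on $[0,T]$.
\end{lem}
\begin{proof}
By \eqref{coord}, $\Lambda w=\lambda\dot w-(\lambda V+\kappa)w'-w''-\Delta_\G w$. Insert \eqref{hat} and use $\zeta/g=-K(\eta,\eta)-i\eta\cdot\nabla_\G\log g$. The result is
\begin{align*}
\Lambda w={}&\lambda\dot w-\Delta_\G w+\eta\cdot\nabla_\G(\eta\cdot\nabla_\G w)+\nabla_\G\log g\cdot\nabla_\G w\\
&-(V+\eta\cdot\nabla_\G\log g)\,\eta\cdot\nabla_\G w+iY\cdot\nabla_\G w,
\end{align*}
with the real vector field $Y=(\kappa+\alpha V+K(\eta,\eta))\eta-2K\eta$. Set
\[
\mathcal Aw=-g\dv_\G\big(g^{-1}(I-\eta\otimes\eta)\nabla_\G w\big).
\]
Since $|\eta|<1$, the operator $\mathcal A$ is elliptic. It is symmetric and nonnegative in $L^2(g^{-1}dS)$. We can now write
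\[
\Lambda w=\lambda\dot w+\mathcal Aw+iY\cdot\nabla_\G w-(V+\dv_\G\eta)\,\eta\cdot\nabla_\G w .
\]

If $\alpha>0$, then $\re\lambda^{-1}>0$, and the problem is a linear strongly parabolic system on a closed manifold.

If $\alpha=0$, then $V+\dv_\G\eta=0$ by \eqref{flow}, and the equation is
\[
\dot w+Y\cdot\nabla_\G w=i\mathcal Aw+ic\re w-iR .
\]
Add $-h\mathcal Aw$, with $h>0$, to the right side, and let $w_h$ solve this parabolic problem. The commutator of $(1+\mathcal A)^j$ with $\partial_t+Y\cdot\nabla_\G$ has order $2j$. The operator $i\mathcal A$ is skew, and $Y\cdot\nabla_\G$ is skew up to a bounded term. In the norm of $L^2(g^{-1}dS)$, elliptic regularity then gives
\[
\frac d{dt}\|(1+\mathcal A)^jw_h\|^2\le C_j\big(1+\|(1+\mathcal A)^jw_h\|^2\big)
\]
for every $j$, uniformly in $h$. Let $h\to0$.
\end{proof}

\section{Derivation of the equations for $\Phi^{(N)}$}
\subsection{Expansions in $\e$}
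We say that an $\e$-dependent function $R$ on $\NN_t$, $t\in[0,T]$, belongs to $\OO^j$ if
\[
R=\e^jB(\e,z,s,t),
\]
where $B$ is smooth for $0\le\e\le1$, $|\e z|\le\delta$, and each derivative of $B$ is bounded by a polynomial in $|z|$. Its leading coefficient is $[R]_j=B(0,\cdot)\in\PP$. The following rules come from the chain rule and Taylor's formula.
\begin{enumerate}
\item[(a)] $\OO^j\OO^l\subset\OO^{j+l}$, and $\nabla$, $\partial_t$ map $\OO^j$ into $\OO^{j-1}$.
\item[(b)] If $R\in\OO^j$, then $R-\e^j[R]_j\in\OO^{j+1}$.
\item[(c)] A smooth function that is independent of $\e$ and is $O(|r|^j)$ belongs to $\OO^j$.
\item[(d)] If $B\in\OO^0$ is real, then $\tanh$ and its derivatives, evaluated at $z+B$, belong to $\OO^0$.
\end{enumerate}
On $\G_t$ we have $|\nabla\rho|^2=\nabla\Phi_0\cdot\nabla\rho=g^2$. Hence, for $W\in\PP$,
\begin{equation}\label{inner}
\Delta W-\e^{-2}g^2W_{zz}\in\OO^{-1},\qquad\nabla\Phi_0\cdot\nabla W-\e^{-1}g^2W_z\in\OO^0 .
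\end{equation}
The operator to be inverted at each order, and the associated average, are
\[
\LL W=-g^2(W_{zz}-2\tanh z\,W_z),\qquad\langle R\rangle=\frac12\int_\R R\,\sech^2z\,dz .
\]
The kernel of $\LL$ in $\PP$ consists of the complex functions of $(s,t)$. They correspond to translation and rotation of the profile.

\begin{lem}\label{L4}
Let $R\in\PP$. The equation $\LL W=R$ has a solution in $\PP$ if and only if $\langle R\rangle=0$.
\end{lem}
\begin{proof}
Since $\LL W=-g^2\cosh^2z\,(\sech^2z\,W_z)_z$, the condition is necessary. If it holds, take $W(0,s,t)=0$ and
\[
W_z=\frac{\cosh^2z}{g^2}\int_z^\infty R\,\sech^2y\,dy=-\frac{\cosh^2z}{g^2}\int_{-\infty}^zR\,\sech^2y\,dy .
\]
Use the first formula for $z\ge0$ and the second for $z\le0$. They show that $W_z$ and its derivatives in $(s,t)$ grow polynomially. The equation then gives the same for higher derivatives in $z$.
\end{proof}

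\subsection{Analysis of the compatibility conditions}
\subsubsection{Zero order term in $\e$}
By Lemma \ref{L2}, $\e^{-1}\tanh z\,\Theta(\Phi_0)\in\OO^1$. Thus $[\RS(\Phi_0)]_0$ is the left side of \eqref{flowc}, which does not depend on $z$. The compatibility condition $\langle[\RS(\Phi_0)]_0\rangle=0$ is exactly the flow \eqref{flow}. It gives $\RS(\Phi_0)\in\OO^1$.

\subsubsection{First order term in $\e$}
Expanding in $\rho=\e z$, we find
\[
[\RS(\Phi_0)]_1=c_1(s,t)\,z+c_2(s,t)\,z^2\tanh z
\]
with smooth $c_1,c_2$. This is odd in $z$, so the compatibility condition holds with $w_1=0$. Let $W_1\in\PP$ solve $\LL W_1=-[\RS(\Phi_0)]_1$, and put $\Phi^{(1)}=\Phi_0+\e^3W_1$. By \eqref{inner},
\[
\Theta(\Phi^{(1)})-\Theta(\Phi_0)-2\e^2g^2\partial_zW_1\in\OO^3 .
\]
Also $\tanh(\re\Phi^{(1)}/\e)-\tanh z\in\OO^2$. Hence
\[
\RS(\Phi^{(1)})-\RS(\Phi_0)-\e\LL W_1\in\OO^2,
\]
and so $\RS(\Phi^{(1)})\in\OO^2$. Set $\theta=[\Theta(\Phi^{(1)})]_2\in\PP$.

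\subsubsection{$n$-th order term in $\e$, $n\ge2$}
\begin{lem}\label{L5}
The functions $w_n,W_n$ can be chosen so that, for every $n\ge1$,
\begin{equation}\label{ind}
\begin{gathered}
\Phi^{(n)}-\Phi_0\in\OO^2,\qquad\nabla(\Phi^{(n)}-\Phi_0)\in\OO^2,\\
\Theta(\Phi^{(n)})-\e^2\theta\in\OO^3,\qquad\RS(\Phi^{(n)})\in\OO^{n+1}.
\end{gathered}
\end{equation}
\end{lem}
\begin{proof}
The case $n=1$ has just been done. Let $n\ge2$, and suppose that \eqref{ind} holds at the step $n-1$. Put $\Phi=\Phi^{(n-1)}$ and $\Psi=\e^n\hat w+\e^{n+2}W$, with $w$ and $W$ to be chosen. Both $\Psi$ and $\nabla\Psi$ belong to $\OO^n$. We have
\[
\Theta(\Phi+\Psi)-\Theta(\Phi)=2\nabla\Phi_0\cdot\nabla\Psi+2\nabla(\Phi-\Phi_0)\cdot\nabla\Psi+\nabla\Psi\cdot\nabla\Psi .
\]
The last two terms are in $\OO^{n+2}$. By Lemma \ref{L2}, so is $\e^n\nabla\Phi_0\cdot\nabla\hat w$. Therefore
\begin{equation}\label{dTheta}
\Theta(\Phi+\Psi)-\Theta(\Phi)-2\e^{n+1}g^2W_z\in\OO^{n+2}.
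\end{equation}
The first three properties in \eqref{ind} thus hold for any choice of $w$ and $W$.

Next, $\re\Phi/\e-z\in\OO^1$ and $2n-2\ge n$. Taylor's formula gives
\[
\tanh\frac{\re(\Phi+\Psi)}\e-\tanh\frac{\re\Phi}\e-\e^{n-1}\sech^2z\,\re w\in\OO^n .
\]
By \eqref{inner} we also have
\[
(\lambda\partial_t-\Delta)\Psi-\e^n(\Lambda w-g^2W_{zz})\in\OO^{n+1}.
\]
Combine these two relations with \eqref{dTheta}, and write $R_n=[\RS(\Phi)]_n$. We find $\RS(\Phi+\Psi)\in\OO^n$ and
\[
[\RS(\Phi+\Psi)]_n=R_n+\Lambda w+\theta\sech^2z\,\re w+\LL W .
\]
By Lemma \ref{L4}, some $W\in\PP$ makes this vanish precisely when
\[
\Lambda w+\langle\theta\sech^2z\rangle\re w=-\langle R_n\rangle .
\]
Lemma \ref{L3} provides such a $w=w_n$, and Lemma \ref{L4} then provides $W=W_n$.
\end{proof}

\section{Proof of Theorem \ref{T1}}
Take $\Phi^{(N)}$ from Lemma \ref{L5}. Then \eqref{close} follows from \eqref{ind}. Write $F=f+i\varphi=\Phi^{(N)}/\e$. For small $\e$ we have $2L\e<\delta/2$, and on $\{|z|\le2L\}$
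\begin{equation}\label{fz}
|f-z|\le C\e(1+|z|)^C\le1 .
\end{equation}
On this set $|\partial^\beta F|\le C_\beta\e^{-|\beta|}(1+|z|)^{C_\beta}$ for $\beta\ne0$. Every derivative of $\mb$ of positive order is $O(\sech f)$. Hence
\[
|\partial^\beta\,\mb(F)|\le C_\beta\,\e^{-|\beta|}e^{-|z|/2}\qquad(\beta\neq0,\ |z|\le2L).
\]

On $\{|z|\le L\}$, Lemma \ref{L1} gives
\[
R^{(N)}=\e^{-1}\big(\re\RS(\Phi^{(N)})\,\partial_f\mb(F)+\im\RS(\Phi^{(N)})\,\partial_\varphi\mb(F)\big).
\]
Since $\RS(\Phi^{(N)})\in\OO^{N+1}$, and the factor $\sech f$ absorbs all polynomials in $z$, \eqref{bounds} holds there.

On $\{L\le|z|\le2L\}$, the difference between $m^{(N)}$ and the nearer pole is smaller than any power of $\e$, together with all its derivatives. The same is then true of $R^{(N)}$. Elsewhere $m^{(N)}=\pm e_3$ solves \eqref{LLG} exactly. \qed

\section{Appendix}
In this section $n=m^{(N)}$, and $\|\cdot\|$ is the norm of $L^2(\R^d)$. We call a smooth $\e$-dependent function \emph{moderate} if each of its derivatives is bounded by $C\e^{-M}$, with an exponent $M$ that does not depend on $N$. Exponents $M$ may change from line to line. Once $k$ is fixed, they depend only on $d$ and $k$.

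\subsection*{A.1: The equation for the difference}
Choose a frame $(E_1,E_2)$ along $n$ by parallel transport, first along $\{0\}\times[0,T]$ and then along the rays from the origin. The curvature
\[
\mathcal F_{jl}=\partial_jA_l-\partial_lA_j=-n\cdot(\partial_jn\times\partial_ln)
\]
is moderate by \eqref{bounds}, and is supported in a fixed ball. In this frame
\[
A_j=\int_0^1\sigma\xi_l\,\mathcal F_{lj}(\sigma\xi,t)\,d\sigma\quad(1\le j\le d),\qquad A_t=\int_0^1\xi_l\,\mathcal F_{lt}(\sigma\xi,t)\,d\sigma .
\]
So $A$ is moderate. Since $\partial_jE_1=A_jE_2-(\partial_jn\cdot E_1)n$, and similarly for $E_2$, the frame is moderate too.

Let $p_j$, $c$ and $R$ be the complex coordinates of $\partial_jn$, $P_ne_3$ and $R^{(N)}$. Write $p=(p_1,\dots,p_d)$ and $\Delta_A=D_jD_j$, the sum being over spatial indices. We represent a map $m$ with $m\neq-n$ by a complex function $v$, through stereographic projection:
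\begin{equation}\label{chart}
m=\frac{2\re v\,E_1+2\im v\,E_2+(1-|v|^2)\,n}{1+|v|^2}.
\end{equation}

\begin{lem}\label{L6}
The map $m$ solves \eqref{LLG} if and only if
\begin{equation}\label{veq}
\lambda D_tv=\Delta_Av+Uv-q\bar v+Z(v,Dv)-\tfrac12R,
\end{equation}
where
\[
U=\frac12|\nabla n|^2+\frac{1-n_3^2}{2\e^2}-\frac{n_3^2}{\e^2}-\frac{Gn_3}\e,\qquad q=\frac12\Big(p\cdot p-\frac{c^2}{\e^2}\Big).
\]
The function $Z$ is smooth in $v$, has moderate coefficients, and vanishes to second order at $(v,Dv)=0$. It is a complex polynomial in $Dv$, with no dependence on $\overline{Dv}$. It satisfies
\begin{equation}\label{Zb}
|Z|\le C\e^{-M}|v|\,(|v|+|Dv|)\qquad\text{if }|v|+|Dv|\le1 .
\end{equation}
The coefficients $B_j=\partial Z/\partial(D_jv)$ satisfy
\begin{equation}\label{ReB}
\re B_j=\partial_j\log\omega,\qquad\omega=(1+|v|^2)^{-2}.
\end{equation}
\end{lem}
\begin{proof}
In the chart \eqref{chart} the metric of the sphere is $4\omega|dv|^2$. Its Christoffel symbol is $-2\bar v/(1+|v|^2)$, and $m\times$ is multiplication by $i$. The derivative $\partial_j$ of the frame $(E_1,E_2,n)$ is an infinitesimal rotation. In the chart it is the vector field $iA_jv+\frac12(p_j+\bar p_jv^2)$, whose derivative in $v$ is $iA_j+\bar p_jv$. Hence $\partial_jm$ has the coordinate
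\[
\DD_jv=D_jv+\tfrac12(p_j+\bar p_jv^2).
\]
Likewise, the covariant derivative of a tangent field along $m$ with coordinate $X$ has the coordinate
\[
D_jX+\bar p_jvX-\frac{2\bar v}{1+|v|^2}\,\DD_jv\,X .
\]
Furthermore
\[
m_3=\frac{2\re(\bar cv)+n_3(1-|v|^2)}{1+|v|^2}.
\]
Its gradient on the sphere is $P_me_3$, and has the coordinate $\frac12(c-2n_3v-\bar cv^2)$. Therefore \eqref{LLG} reads
\begin{align*}
\lambda\DD_tv={}&\Delta_Av+\tfrac12D_jp_j+\tfrac12\overline{D_jp_j}\,v^2+\bar p_jv\,(D_jv+\DD_jv)-\frac{2\bar v}{1+|v|^2}\,\DD_jv\,\DD_jv\\
&+\frac12\Big(\frac{m_3}{\e^2}+\frac G\e\Big)(c-2n_3v-\bar cv^2).
\end{align*}
Move $\frac12\lambda(p_t+\bar p_tv^2)$ to the right side. The terms independent of $v$ then sum to $-\frac12R$. The linear terms are
\[
\Delta_Av+\tfrac12|p|^2v-\tfrac12(p\cdot p)\bar v+\e^{-2}\re(\bar cv)\,c-(\e^{-2}n_3^2+\e^{-1}Gn_3)v .
\]
Since $|c|^2=1-n_3^2$, they equal $\Delta_Av+Uv-q\bar v$. The remaining terms define $Z$. Each of them contains a factor $v$ or $\bar v$, which gives \eqref{Zb}. Finally
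\[
B_j=2\bar p_jv-\frac{4\bar v}{1+|v|^2}\,\DD_jv .
\]
The terms containing $p_j$ cancel in the real part. This leaves $\re B_j=-4\re(\bar vD_jv)/(1+|v|^2)$, which is \eqref{ReB}.
\end{proof}

\subsection*{A.2: The spectral estimate}
The potential $U$ has size $\e^{-2}$, and so has each of the two terms of $q$. The first inequality below says that these two terms cancel. This is all that is needed in $L^2$ when $\alpha=0$. The second inequality is needed when $\alpha>0$. Its proof adapts Bogomolny's completion of the square \cite{Bo}, with the anisotropy in the role of an extra coordinate.

\begin{lem}\label{L7}
For small $\e$, all $t\in[0,T]$ and all $v\in H^1(\R^d;\mathbb C)$,
\[
\|q\|_{L^\infty}\le C,\qquad Q(v):=\int\big(|Dv|^2-U|v|^2\big)\,d\xi\ge-C\|v\|^2 .
\]
\end{lem}
\begin{proof}
The modulus of $q$ does not depend on the frame. On $\{|z|\le L\}$, \eqref{polar} gives
\[
|q|=\tfrac12\e^{-2}\sech^2f\,|\Theta(\Phi^{(N)})|.
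\]
This is bounded, by \eqref{close} and \eqref{fz}. Elsewhere $q$ is smaller than any power of $\e$.

For the second bound we may take $v$ smooth with compact support. Introduce an additional index $0$, with
\[
\partial_0=0,\qquad A_0=n_3/\e,\qquad D_0=iA_0 .
\]
In the rest of this proof $j,l$ run over $0,\dots,d$, and $\mathcal F_{jl}=\partial_jA_l-\partial_lA_j$. Put $\Pi=(D_0v,\dots,D_dv)$ and $\mathcal E=\e^{-1}e_\e(n)$. Then
\begin{equation}\label{Q1}
Q(v)=\int\Big(|\Pi|^2-\mathcal E|v|^2+G\im(\bar v\Pi_0)\Big)\,d\xi .
\end{equation}

On $\NN_t$ the vectors $a=(0,\nabla\re\Phi_0)$ and $b=(1,\nabla\im\Phi_0)$ are linearly independent. Define
\[
X_{jl}=\chi(2\rho/\delta)\,\frac{a_jb_l-a_lb_j}{|a\wedge b|},
\]
extended by zero. The matrix $X$ is smooth, real, skew and independent of $\e$. Its operator norm is at most one, so the Hermitian matrix $I+iX$ lies between $0$ and $2$. Hence
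\[
\mathcal B:=\bar\Pi\cdot(I+iX)\Pi=|\Pi|^2-X_{jl}\im(\bar\Pi_j\Pi_l)\ge\tfrac12|(I+iX)\Pi|^2 .
\]
For all $j,l$, including the index $0$, we have $[D_j,D_l]=i\mathcal F_{jl}$ and
\[
\partial_j\im(\bar v\Pi_l)=\im(\bar\Pi_j\Pi_l)+\im(\bar vD_jD_lv).
\]
Integration by parts turns \eqref{Q1} into
\begin{equation}\label{Q2}
Q(v)=\int\mathcal B\,d\xi-\int\big(\tfrac12X_{jl}\mathcal F_{jl}+\mathcal E\big)|v|^2d\xi+\int y_l\im(\bar v\Pi_l)\,d\xi ,
\end{equation}
where $y_l=G\delta_{l0}-\partial_jX_{jl}$.

We claim that $\frac12X_{jl}\mathcal F_{jl}+\mathcal E$ is bounded. Outside $\{|z|\le L\}$ both terms are smaller than any power of $\e$. On $\{|z|\le L\}$ we have $\chi(2\rho/\delta)=1$. Let $a^\e,b^\e$ be defined like $a,b$, with $\Phi^{(N)}$ in place of $\Phi_0$. Since $\mathcal F$ does not depend on the frame, \eqref{polar} gives
\[
\mathcal F_{jl}=-\frac{\sech^2f}{\e^2}\,(a^\e_jb^\e_l-a^\e_lb^\e_j),\qquad\mathcal E=\frac{\sech^2f}{2\e^2}\,(|a^\e|^2+|b^\e|^2).
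\]
By \eqref{close},
\[
\tfrac12X_{jl}\mathcal F_{jl}+\mathcal E=\frac{\sech^2f}{\e^2}\Big(\tfrac12(|a|^2+|b|^2)-|a\wedge b|+O\big(\e^2(1+|z|)^C\big)\Big).
\]
Now $|b|\ge1$, and by Lemma \ref{L2}
\[
\tfrac14(|a|^2+|b|^2)^2-|a\wedge b|^2=\tfrac14|\Theta(\Phi_0)|^2=O(\e^4z^4).
\]
The claim follows.

For the last term of \eqref{Q2}, note that $\re(\bar v\Pi_j)=\frac12\partial_j|v|^2$, also for $j=0$. Therefore
\[
\im(\bar v\Pi_l)=\im\big(\bar v\,((I+iX)\Pi)_l\big)-\tfrac12X_{lj}\partial_j|v|^2 .
\]
The functions $y_l$ and $\partial_j(y_lX_{lj})$ are bounded independently of $\e$. After one more integration by parts,
\[
\Big|\int y_l\im(\bar v\Pi_l)\,d\xi\Big|\le C\|v\|\Big(\int\mathcal B\,d\xi\Big)^{1/2}+C\|v\|^2 .
\]
Young's inequality and \eqref{Q2} complete the proof.
\end{proof}

\subsection*{A.3: Proof of Theorem \ref{T2}}
Write $\lambda^{-1}=\mu-i\mu'$, where $\mu=\alpha/(1+\alpha^2)\ge0$ and $\mu'=1/(1+\alpha^2)$. Let $v_0$ represent $m_0^\e$ in \eqref{chart}. The frame is moderate and $H^k$ is an algebra. The hypothesis and \eqref{bounds} thus give
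\begin{equation}\label{data}
\|v_0\|_{H^k}+\sup_t\|R\|_{H^k}\le C\e^{N-M}.
\end{equation}

\medskip\noindent\textbf{Step 1: Regularization.}
Add $\lambda h\Delta_Av$, with $0<h\le1$, to the right side of \eqref{veq}. The result is a semilinear parabolic equation whose nonlinearity is locally Lipschitz from $H^k$ to $H^{k-1}$. It has a solution with datum $v_0$ that is continuous in $H^k$ and smooth for $t>0$. This solution exists as long as its $H^k$ norm stays bounded.

We estimate it, uniformly in $h$, on an interval where
\begin{equation}\label{boot}
\|v\|_{H^k}\le\e^{M_1}.
\end{equation}
Since $k>d+2$, we have $H^k\subset W^{k/2+1,\infty}$. We fix $M_1=M_1(d,k)$ so large that, for $N\ge M_1$, \eqref{boot} implies
\begin{equation}\label{small}
\tfrac12\le\omega\le1,\qquad|Z|\le C|v|,\qquad|B|+|\nabla B|+|\nabla\omega|+|\nabla^2\omega|+|\partial_t\omega|\le C .
\end{equation}
The bound on $\partial_t\omega$ uses the equation for $v$. We also take $M_1$ at least as large as the exponent in \eqref{Rem} below, which does not depend on $M_1$.

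\medskip\noindent\textbf{Step 2: The $L^2$ estimate.}
The operator $\Delta_A+U$ is symmetric. Hence
\[
\frac12\frac d{dt}\|v\|^2=-\mu Q(v)-h\|Dv\|^2+\re\Big(\lambda^{-1}\!\int\bar v\,\big(Z-q\bar v-\tfrac12R\big)\,d\xi\Big).
\]
By Lemma \ref{L7} and \eqref{small},
\begin{equation}\label{L2est}
\frac d{dt}\|v\|^2\le C\|v\|^2+\|R\|^2 .
\end{equation}

\medskip\noindent\textbf{Step 3: The $H^k$ estimate.}
Let $u=\Delta_A^{k/2}v$. The operator $\Delta_A^{k/2}-\Delta^{k/2}$ has order at most $k-1$ and moderate coefficients. By interpolation,
\begin{equation}\label{ell}
\|v\|_{H^k}\le C\|u\|+C\e^{-M}\|v\|,\qquad\|v\|_{H^{k+1}}\le C\|Du\|+C\e^{-M}\|v\| .
\end{equation}
Applying $\Delta_A^{k/2}$ to the regularized equation gives
\begin{equation}\label{ueq}
\lambda D_tu=(1+\lambda h)\Delta_Au+B_jD_ju+Uu-q\bar u+\mathcal R,
\end{equation}
with
\begin{equation}\label{Rem}
\|\mathcal R\|\le C\e^{-M}\big(\|v\|_{H^{k-1}}+\|v\|_{H^k}^2+\|R\|_{H^k}\big).
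\end{equation}

To check \eqref{Rem}, consider first the linear terms. The commutators of $\Delta_A^{k/2}$ with $D_t$ and with $U$ have order at most $k-1$ and moderate coefficients. The same is true of $v\mapsto\Delta_A^{k/2}(q\bar v)-q\bar u$.

In $\Delta_A^{k/2}Z$, the only term with $k+1$ derivatives on one factor is $B_j\partial_j\Delta^{k/2}v$, because $Z$ does not depend on $\overline{Dv}$. This term cancels in $\Delta_A^{k/2}Z-B_jD_ju$. Since $Z$ vanishes to second order, every remaining term is bounded by $C\e^{-M}$ times a product of at least two derivatives of $v$, each of order between $0$ and $k$. At most one of these orders exceeds $k/2+1$. We estimate the highest factor in $L^2$ and the others in $L^\infty$. This proves \eqref{Rem}.

By \eqref{boot}, \eqref{ell} and interpolation, it follows that
\begin{equation}\label{Rem2}
\|\mathcal R\|\le C\|u\|+C\e^{-M}\big(\|v\|+\|R\|_{H^k}\big).
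\end{equation}

The term $B_jD_ju$ would lose a derivative. As is usual for Schr\"odinger maps \cite{SSB}, the metric of the sphere serves as a weight that removes the loss. Multiply \eqref{ueq} by $\lambda^{-1}\omega\bar u$, integrate, and take the real part. We treat the terms in turn.

By \eqref{ReB}, $\Delta_Au+(\re B_j)D_ju=\omega^{-1}D_j(\omega D_ju)$. These two terms contribute exactly
\[
-\mu\int\omega|Du|^2d\xi .
\]

Let $I=\int\omega\,(\im B_j)\,\bar uD_ju\,d\xi$. The term $i(\im B_j)D_ju$ contributes $\mu'\re I-\mu\im I$. Here
\[
\re I=-\frac12\int\dv(\omega\im B)\,|u|^2d\xi .
\]
By \eqref{small}, this contribution is at most $C\|u\|^2+\frac\mu2\int\omega|Du|^2d\xi$.

Since $U$ is real, the term $Uu$ contributes $\mu\int\omega U|u|^2d\xi\le C\mu\e^{-2}\|u\|^2$. Use $\|u\|\le C\e^{-M}\|v\|_{H^k}$, interpolate $H^k$ between $L^2$ and $H^{k+1}$, and apply \eqref{ell}. The contribution is then at most
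\[
\frac\mu2\int\omega|Du|^2d\xi+C\e^{-M}\|v\|^2 .
\]

The regularizing term contributes at most $\frac h2\int\Delta\omega\,|u|^2d\xi\le C\|u\|^2$. By Lemma \ref{L7}, the term $q\bar u$ contributes at most $C\|u\|^2$. The same bound holds for the term containing $\partial_t\omega$. Adding these estimates and using \eqref{Rem2}, we obtain for every $\alpha\ge0$
\begin{equation}\label{Hkest}
\frac d{dt}\int\omega|u|^2d\xi\le C\int\omega|u|^2d\xi+C\e^{-M}\big(\|v\|^2+\|R\|_{H^k}^2\big).
\end{equation}
Negative powers of $\e$ occur here only in the source term, and not in the growth rate.

\medskip\noindent\textbf{Step 4: Existence and the error bound.}
Apply Gronwall's inequality first to \eqref{L2est} and then to \eqref{Hkest}. With \eqref{data} and \eqref{ell}, we get
\[
\|v\|_{H^k}\le C\e^{N-M_2},\qquad M_2=M_2(d,k),
\]
as long as \eqref{boot} holds. If $N>M_1+M_2$ and $\e$ is small, then \eqref{boot} holds strictly at $t=0$ and is strictly improved by this bound. So the regularized solutions exist on $[0,T]$ and satisfy the bound there.

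Their time derivatives are bounded in $H^{k-2}$, uniformly in $h$. As $h\to0$, a subsequence converges in $C([0,T];C^2_{\rm loc})$ to a solution of \eqref{veq} with the same bounds. Define $m^\e$ by \eqref{chart}. Passing from $v$ to $m^\e-n$ costs a fixed power of $\e$ in $H^k$. Hence \eqref{err} holds, with $M_*\ge M_1+M_2+3$ depending only on $d$ and $k$.

\medskip\noindent\textbf{Step 5: Uniqueness.}
Fix $\e$. Represent a second solution by \eqref{chart}, now with $m^\e$ in place of $n$. As a frame take $(E_1,E_2)$ transported along the short geodesic from $n$ to $m^\e$. This representation is possible for a short time after any instant at which the two solutions agree. Equation \eqref{veq} holds with $R=0$, with bounded $U$ and $q$, and with $|Z|\le C_\e|v|$. The identity of Step 2 gives $\frac d{dt}\|v\|^2\le C_\e\|v\|^2$. So the two solutions coincide on $[0,T]$.

\medskip\noindent\textbf{Step 6: The limit.}
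By \eqref{err}, $m^\e-n=O(\e^3)$ in $C^1$ and in $H^1$. By \eqref{Phi0} and \eqref{close},
\[
|\Phi^{(N)}-(gr+i\psi)|\le C\e^2(1+|z|)^C .
\]
The differential of $\mb$ has norm $\sech f$, so (i) holds on $\{|z|\le L\}$. On the rest of $\NN_t$, both $n$ and $\mb((gr+i\psi)/\e)$ differ from the same pole by less than any power of $\e$. Outside $\NN_t$, $n$ equals that pole. This proves (i).

By (i), $m_3^\e$ changes sign along each normal segment, and can vanish only where $|r|\le C\e^2$. On $\{|z|\le1\}$ we have $\partial_rn_3\le-1/(C\e)$, and so the same kind of bound holds for $m_3^\e$. The implicit function theorem gives (ii).

Finally, $e_\e(m^\e)-e_\e(n)\to0$ in $L^1$, and $e_\e(n)$ is negligible outside $\{|z|\le L\}$. On that set
\[
e_\e(n)=\frac{\sech^2f}{2\e}\big(|\nabla\Phi^{(N)}|^2+1\big)=\frac{g^2}\e\sech^2z+O(e^{-|z|}),
\]
while $d\xi=\e g^{-1}(1+O(\e|z|))\,dz\,dS$. Integrating in $z$ gives (iii). \qed

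\end{document}
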